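# Real Opers and the Spectrum of the Complex Toda Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analytic Langlands correspondence over $\mathbb C$ for $\mathrm{PGL}_N$, for every $N\ge2$, on the sphere with two irregular singularities of slope $1/N$. The quantum Hitchin system in this case is the closed Toda chain with complex coordinates. We show that its square-integrable eigenfunctions form an orthogonal basis, with exactly one element for each oper whose monodromy and Stokes data are real. The Hecke operators of the standard representation are compact, normal and commuting, and their eigenvalues are explicit bilinear expressions in the solutions of the oper. As a consequence we obtain exact quantization conditions in terms of the connection matrix between the two singularities.

## 1 Introduction

This paper determines the spectrum of the closed $N$-particle Toda chain when its coordinates are complex.

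For real coordinates the potential is confining, and the eigenstates are classified by solutions of the Baxter equation [1–6]. For complex coordinates the Hamiltonians are holomorphic differential operators, and even the existence of one eigenstate is not obvious. To define them, fix $N\ge2$ and $g\in\mathbb C^\times$, write $\theta_j=x_j\partial_{x_j}$, and set
$$
\mathsf L_j(s)=\begin{pmatrix}s+\theta_j& g/x_j\\ x_j&0\end{pmatrix},\qquad 
\mathsf t(s)=\operatorname{tr}\mathsf L_N(s)\cdots \mathsf L_1(s)=\sum_{k=0}^N\mathsf t_ks^k. \tag{1.1}
$$
We let these operators act on the torus $T=(\mathbb C^\times)^N/\mathbb C^\times$. There $\mathsf t_N=1$, $\mathsf t_{N-1}=0$ and $\mathsf t_{N-2}=-\frac12\sum\theta_j^2+g\sum x_j/x_{j+1}$, with indices taken modulo $N$. Denoting formal adjoints by $\dagger$, the spectral problem is
$$
\mathsf t_k\psi=u_k\psi,\qquad \mathsf t_k^\dagger\psi=\bar u_k\psi\qquad(0\le k\le N-2),\qquad \psi\in L^2(T). \tag{1.2}
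$$
To each $u\in\mathbb C^{N-1}$ one also attaches an oper, namely the ordinary differential operator
$$
L_u=t_u(\theta)-z-\frac{\kappa}{z},\qquad t_u(s)=s^N+\sum_{k=0}^{N-2}u_ks^k,\qquad \theta=z\partial_z,\qquad\kappa=(-g)^N. \tag{1.3}
$$
It has irregular singularities of slope $1/N$ at $z=0$ and $z=\infty$.

The analytic Langlands correspondence was conjectured by Teschner [7] and by Etingof, Frenkel and Kazhdan [8, 9]. It predicts that problems such as (1.2) have a discrete spectrum labeled by real opers, and that the eigenfunctions diagonalize a family of compact Hecke operators. Wild ramification was brought into this framework in [10, Sec. 2.14] and [11]. For the opers (1.3), Baerman, Ravazzini and Teschner [12, Sec. 1.4] distinguish two versions of the correspondence. They prove the one for the real Toda chain and describe the one over $\mathbb C$ as a prediction.

Our main result, stated in Theorem 1 and Corollary 1, is a proof of the version over $\mathbb C$ for all $N$ and $g$. As far as we know, the bijection between eigenstates and real opers over $\mathbb C$ had not been established for a simple group of rank greater than one, nor in a case where reality involves Stokes data.

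Section 2 states the results and Section 3 compares them with the general conjectures and with earlier work. Section 4 characterizes the real opers. The theorem is proved in Section 5 and its corollary in Section 6, and Section 7 lists some remaining questions. Appendix A fixes our conventions for the Mellin transform. Appendix B proves the Plancherel theorem for the open chain, on which the separation of variables rests.

## 2 Main Results

Let $M$ be the monodromy of $L_u$, acting on its $N$-dimensional space of solutions on the universal cover of $\mathbb C^\times$. Along a generic ray tending to $0$ or $\infty$, the solutions are filtered by their rate of growth. This gives a complete flag, called the Stokes flag of the ray. We call $L_u$ **real** if the space of solutions has an antilinear involution that commutes with $M$ and preserves all Stokes flags. Let $\mathcal R$ be the set of $u$ for which $L_u$ is real.

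Put $w=z^{1/N}$. Let $\phi^{(\infty)}$ be the solution asymptotic to $w^{-(N-1)/2}e^{Nw}$ on the ray $\arg w=\pi$, where it has the fastest possible decay. The solutions $\phi_k=M^k\phi^{(\infty)}$, $0\le k<N$, form a basis. We define the dual basis $\phi_k^*$ and the function $\beta_u$ by
$$
\sum_k(\theta^j\phi_k)\,\phi_k^*=\delta_{j,N-1}\quad(0\le j<N),\qquad\qquad \beta_u=\sum_k\phi_k\,\overline{\phi_k^*}. \tag{2.1}
$$

Write $\mathbf e(a)=e^{a-\bar a}$ and $d^\times a=d^2a/(\pi|a|^2)$. The Hecke operator at $z\in\mathbb C^\times$ acts on $f\in C_c^\infty(T)$ by
$$
H_zf(x)=\int_{a_1\cdots a_N=z}\mathbf e\Big(\sum_{j=1}^N\Big(a_j+\frac{g\,x_j}{a_jx_{j+1}}\Big)\Big)\,f(x/a)\;d^\times a_1\cdots d^\times a_{N-1}. \tag{2.2}
$$
Finally, let $\mathcal H_u$ be the space of solutions of (1.2), with the equations understood in the sense of distributions.

**Theorem 1.** *Let $N\ge2$ and $g\in\mathbb C^\times$.*

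**Part I:** *The space $\mathcal H_u$ is one-dimensional if $u\in\mathcal R$ and zero otherwise. There is an orthogonal decomposition*
$$L^2(T)=\bigoplus_{u\in\mathcal R}\mathcal H_u .$$

**Part II:** *The $H_z$ extend to commuting compact normal operators on $L^2(T)$. They are norm-continuous in $z$, have no common kernel, and have simple joint spectrum. On $\mathcal H_u$ the operator $H_z$ acts by the scalar $\beta_u(z)$.*

To write explicit quantization conditions, let $\phi^{(0)}$ be a solution of fastest decay at $z=0$. Define the connection matrix $E$ by $M^k\phi^{(0)}=\sum_j\phi_jE_{jk}$. If $M$ has distinct eigenvalues $\Sigma_j=e^{2\pi i\sigma_j}$, let $\zeta_j=e^{2\pi i\eta_j}$ be the ratio of the components of $\phi^{(0)}$ and $\phi^{(\infty)}$ along the $j$-th eigenvector.

**Corollary 1.**

**Part I:** *Problem (1.2) has a nonzero solution if and only if $\det(s-M)$ has real coefficients and $E$ is a multiple of a real matrix. When the $\Sigma_j$ are distinct, this means that for some permutation $j\mapsto j'$*
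$$\overline{\Sigma_j}=\Sigma_{j'}\quad\text{and}\quad \overline{\zeta_j}/\zeta_{j'}\ \text{ is independent of } j. \tag{2.3}$$

**Part II:** *The set $\mathcal R$ is infinite, has no accumulation point, and is not contained in any real algebraic hypersurface of $\mathbb C^{N-1}$.*

**Part III:** *The determinants $\det\big(\theta^{j-1}\beta_u(z_i)\big)_{i,j=1}^{N-1}$, $u\in\mathcal R$, form an orthogonal basis of $\bigwedge^{N-1}L^2(\mathbb C^\times)$.*

For the trivial permutation, (2.3) reads $\operatorname{Re}\sigma_j\in\frac12\mathbb Z$ and $\operatorname{Re}(\eta_j-\eta_k)\in\frac12\mathbb Z$. These are conditions of the type anticipated in [7] and [12, Sec. 1.4].

## 3 Relation to the Analytic Langlands Correspondence

The conjectures of [8, 9] concern square-integrable half-densities on a moduli space of $G$-bundles. They assert that

- the Hecke operators are compact, normal and commuting, with no common kernel;
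- the joint eigenvectors are in bijection with the real opers of the dual group;
- the eigenvalues are single-valued bilinear combinations of solutions of the oper and of its conjugate.

Our setting arises as follows. Let $I(1)\supset I(2)$ be the first two Moy–Prasad subgroups of an Iwahori subgroup, so that $I(1)/I(2)\cong\mathbb C^N$. Consider $\mathrm{PGL}_N$-bundles on $\mathbb P^1$ with $I(2)$-level structure at two points, and half-densities that transform there by the characters $\mathbf e(\sum c_j)$ and $\mathbf e(g\sum c_j)$. This is the ramification underlying Kloosterman sheaves [13], imposed twice. The $N$ components of the moduli space are identified by rotating the level structure at one point, and the generic double cosets in each are parametrized by $T$.

On the cover $z=(-\tau)^{-N}$, an elementary modification between generic bundles is a matrix $1+\tau\operatorname{diag}(a)\mathsf S$, where $\mathsf S$ is the cyclic shift. It degenerates at $z=\prod a_j$ and relates the points $x$ and $y=x/a$. Its first-order jets at the two ends are $(a_j)$ and $(y_j/x_{j+1})$. This gives (2.2), which is all that the proofs use. We treat only these Hecke operators, since their joint spectrum is already simple.

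Most earlier results over $\mathbb C$ concern $\mathrm{PGL}_2$. On $\mathbb P^1$ with tame ramification, compactness and an injection of the spectrum into the real opers were proved in [14]. Compactness has since been extended to genus one [15] and to all genera [16], and an approach through separation of variables was developed in [17]. Klyuev and Wang [11] proved compactness and the oper equation for $\mathrm{PGL}_2$ with a different type of wild ramification, leaving open the multiplicities and the condition on the Stokes data. In higher rank, real $\mathrm{SL}_N$-opers on a compact curve were recently shown to be discrete [18].

Several of our tools come from the real Toda chain. The kernel (2.2) is the complex form of the Baxter kernel of Pasquier and Gaudin [3], whose interpretation as a Hecke operator is discussed in [19]. The algebra behind Lemma 4 and (5.5) goes back to [3]. Writing Hecke operators as averages of unitary operators, and using their asymptotics to exclude a common kernel, are ideas from [14]. Our separation of variables is that of Sklyanin [2], in the recursive form of Kharchev and Lebedev [4]. Unitarity of such transforms was proved by other methods for the real chain [6] and for $\mathrm{SL}(2,\mathbb C)$ spin chains [20].

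## 4 Real Opers and the Connection Matrix

In the variable $w$, the singularity at infinity has Poincaré rank one, with distinct exponentials $e^{Nw_k}$, where $w_k=e^{2\pi ik/N}w$. The formal solution with exponential $e^{Nw}$ is Borel summable in all directions $|\arg w-\pi|<\frac\pi2+\frac\pi N$ [21]. Hence
$$
\phi^{(\infty)}=w^{-(N-1)/2}e^{Nw}\big(1+O(1/w)\big)\quad\text{on closed subsectors of }|\arg w-\pi|<\pi+\tfrac{\pi}{N};
$$
see also [12, Prop. 5]. On a sector slightly larger than $0\le\arg z\le2\pi$, Cauchy's estimates and Cramer's rule then give
$$
\theta^j\phi_k\simeq w_k^{\,j-\frac{N-1}2}e^{Nw_k},\qquad \theta^j\phi_k^*\simeq\frac{(-1)^j}{N}\,w_k^{\,j-\frac{N-1}2}e^{-Nw_k}\qquad(0\le k<N), \tag{4.1}
$$
with relative errors $O(1/w)$.

In particular the $\phi_k$ form a basis. The Stokes flags in this sector are obtained by ordering them according to $\operatorname{Re}w_k$. All other Stokes flags at infinity are images of these under powers of $M$. It follows that an antilinear map $J$ commuting with $M$ preserves the Stokes flags at infinity if and only if $J\phi^{(\infty)}\in\mathbb C\phi^{(\infty)}$.

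The substitution $z\to g^N/z$ preserves the family (1.3) up to an overall sign, so the same statements hold at zero for $\phi^{(0)}$. Write $\phi^{(0)}=q(M)\phi^{(\infty)}$ with $\deg q<N$. Then $E$ is the matrix of $q(M)$ in the basis $\phi_k$. For distinct eigenvalues,
$$
\zeta_j=q(\Sigma_j),\qquad E=V^{-1}\operatorname{diag}(\zeta_j)\,V,\qquad V_{jk}=\Sigma_j^{\,k}. \tag{4.2}
$$
These bases and formula (4.2) are taken from [12] and [22, Sec. 4].

**Lemma 1.** *The following are equivalent:*

*(a) $u\in\mathcal R$;*

*(b) $\det(s-M)$ has real coefficients and $E$ is a multiple of a real matrix;*

*(c) there is a nonzero tempered distribution $\beta$ on $\mathbb C^\times$ with $L_u\beta=L_u^\dagger\beta=0$.*

*In that case the solutions in (c) are the multiples of $\beta_u$, and*
$$\beta_u=\frac1N|w|^{1-N}\sum_k\mathbf e(Nw_k)+O(|w|^{-N})\qquad(z\to\infty), \tag{4.3}$$
$$|\theta^i\theta^{\dagger j}\beta_u|\lesssim(|z|+|z|^{-1})^{(i+j-N+1)/N},\qquad \big|\det(\theta^i\theta^{\dagger j}\beta_u)_{i,j=0}^{N-1}\big|=1. \tag{4.4}$$

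*Proof.* The $\overline{\phi_k^*}$ form a basis of antiholomorphic solutions of $L_u^\dagger$. Every local solution of the two equations in (c) is smooth by ellipticity, and therefore equals
$$\beta_J=\sum_k(J\phi_k)\overline{\phi_k^*}$$
for a unique antilinear map $J$. This expression does not depend on the choice of basis. Hence $\beta_J$ is single-valued exactly when $J$ commutes with $M$.

Write $J\phi_k=\sum_jc_{jk}\phi_j$. By (4.1), the term $c_{jk}\phi_j\overline{\phi_k^*}$ has size $|c_{jk}||w|^{1-N}e^{N\operatorname{Re}(w_j-w_k)}$. Inverting the two Wronskian matrices, we can extract this term from $\beta_J$ by a differential operator whose coefficients, with all their derivatives, grow polynomially. If $\beta_J$ is tempered, so is each term. Testing against bumps of width $|w|^{-2}$ in $\log z$ then shows that $c_{jk}=0$ whenever $\operatorname{Re}w_j>\operatorname{Re}w_k$ somewhere in the sector. This says that $J$ preserves the Stokes flags.

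Conversely, if $J$ commutes with $M$ and preserves these flags, then $J\phi_k=c\,\phi_k$ for a single constant $c$. Thus $\beta_J=c\beta_u$, which is bounded at infinity. If $c\ne0$, then $c^{-1}J$ is the complex conjugation $J_0$ in the basis $\phi_k$, which is an involution. The same reasoning applies at zero. This proves the equivalence of (a) and (c), and the uniqueness. With (4.1) it also gives (4.3) and the bound in (4.4).

We have seen that (a) holds if and only if $J_0$ commutes with $M$ and preserves $\mathbb C\phi^{(0)}$. Since $M$ is a companion matrix, the first condition says that its characteristic polynomial is real. The second then says that $q$, or equivalently $E$, is real up to a factor. So (a) is equivalent to (b).

Finally, the determinant in (4.4) has the modulus of the product of the Wronskians of the $\phi_k$ and of the $\phi_k^*$. That product is $\pm1$, because differentiating (2.1) shows that $\sum_k\theta^i\phi_k\,\theta^j\phi_k^*$ vanishes for $i+j<N-1$ and equals $\pm1$ for $i+j=N-1$. ∎

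The separation of variables will give the equations in (c) only up to certain error terms. The next lemma removes them.

**Lemma 2.** *Let $p\neq0$ be a polynomial of degree at most $N-2$, and let $\omega,\tilde\omega\in L^2(\mathbb C^\times)$ satisfy $p(\theta)^\dagger\omega=p(\theta)\tilde\omega$. Suppose that each of $L_u^\dagger\omega$ and $L_u\tilde\omega$ is annihilated by an operator $p_1(\theta)p_2(\theta^\dagger)$ with nonzero polynomials $p_1,p_2$. Then $\omega\in\mathbb C\,p(\theta)\beta_u$ if $u\in\mathcal R$, and $\omega=0$ otherwise.*

*Proof.* Let $\mathcal V$ be the span of the functions $\chi(z)\log^k|z|$, over all characters $\chi$ and all $k\ge0$. It has two properties.

1. *A tempered $y$ with $p_1(\theta)p_2(\theta^\dagger)y\in\mathcal V$ lies in $\mathcal V$.* After enlarging $p_1$ we may assume that $p_1(\theta)p_2(\theta^\dagger)y=0$. The $m$-th Fourier coefficient of $y$ in $\arg z$ is then an exponential polynomial in $\log|z|$, with exponents $\pm m+O(1)$. Temperedness bounds the real parts of the exponents independently of $m$, so only finitely many coefficients are nonzero.

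2. *If $y,y'\in\mathcal V$ and $L_u^\dagger y=L_uy'$, then $y=L_uv$ and $y'=L_u^\dagger v$ for some $v\in\mathcal V$.* By induction on the power of the logarithm, it suffices to work in a space $\chi\cdot\mathbb C[z^{\pm1}]\otimes\mathbb C[\bar z^{\pm1}]$. There $L_u$ and $L_u^\dagger$ act on different tensor factors, and both are injective, as the term of top degree shows. The element $L_u^\dagger y=L_uy'$ lies in both images, so it equals $L_uL_u^\dagger v$ for some $v$. Injectivity gives the claim.

The function $p(\lambda)$ has finitely many zeros on the unitary characters. Dividing the Mellin transform of $\omega$ by it, we find a tempered $\Phi$ with $p(\theta)\Phi=\omega$. Since $p(\theta)$ annihilates $p(\theta)^\dagger\Phi-\tilde\omega$, this difference lies in $\mathcal V$. By hypothesis and property 1, so do $L_u^\dagger\omega$ and $L_u\tilde\omega$. Hence $p(\theta)L_u^\dagger\Phi$ and $p(\theta)^\dagger L_u\Phi$ lie in $\mathcal V$, and therefore so do $L_u^\dagger\Phi$ and $L_u\Phi$.

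By property 2 there is $v\in\mathcal V$ such that $\beta=\Phi-v$ solves both equations of Lemma 1(c). By (4.4), $p(\theta)\beta\in L^2$. Thus $\omega-p(\theta)\beta\in\mathcal V\cap L^2=0$, and Lemma 1 concludes the proof. ∎

## 5 Proof of Main Theorem

The proof has four steps.

- We show that the Hecke operators, averaged over $z$, are compact, normal and commuting.
- We show that each joint eigenvector lies in some $\mathcal H_u$ with $u\in\mathcal R$, and has eigenvalue $\beta_u$.
- We determine all the spaces $\mathcal H_u$ by separation of variables.
- We remove the averaging.

### 5.1 Compactness and Commutativity

The phase in (2.2) is
$$W(x,y)=\sum_j(a_j+b_j),\qquad a_j=x_j/y_j,\qquad b_j=g\,y_j/x_{j+1}.$$
For an amplitude $m(a)$, put
$$H[m]f(x)=\int m(a)\,\mathbf e\big(W(x,x/a)\big)f(x/a)\,d^\times a_1\cdots d^\times a_N .$$
Clearly $\|H[m]\|\le\|m\|_{L^1}$. For $h\in C_c^\infty(\mathbb C^\times)$, the averaged operator $H(h)=\int h(z)H_z\,d^\times z$ has amplitude $h(a_1\cdots a_N)$, which is not integrable.

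Fix a smooth radial function $0\le\rho\le1$, equal to $1$ for $|a|\le1$ and to $0$ for $|a|\ge2$. For $0<\epsilon\le1$ we introduce the compactly supported amplitude
$$m_\epsilon(a)=h(a_1\cdots a_N)\prod_j\big(1-\rho(a_j/\epsilon)\big).$$

**Lemma 3.** *The operator $H(h)$ is compact, its norm is bounded by a Schwartz seminorm of $h$, and*
$$\|H(h)-H[m_\epsilon]\|\lesssim\epsilon\,\big\|\widehat{h/|z|}\big\|_{L^1}. \tag{5.1}$$
*As a function of the unitary character $\chi$, the operator $H(h\chi)$ is norm-continuous and tends to zero at infinity.*

*Proof.* Expand the product in $m_\epsilon$ and apply Mellin inversion to $h/|z|$. This reduces (5.1) to the bound $\|H[m]\|\lesssim\epsilon$ for $m=\prod_jm_j(a_j)$, where
$$m_j(a)=|a|\chi(a)\rho(a/\epsilon)\quad(j\in S),\qquad m_j(a)=|a|\chi(a)\quad(j\notin S),$$
$\chi$ is unitary, and $S$ is a nonempty set of indices. On test functions these integrals converge absolutely. By cyclic symmetry we may assume $N\in S$.

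Let $K_j$ be multiplicative convolution with $m_j\mathbf e$ in the $j$-th variable. For $j\in S$ its norm is at most $\|m_j\|_{L^1}\le4\epsilon$. For $j\notin S$ it is unitary: up to the multiplications by $\chi^{\pm1}$, it is
$$f\mapsto|x|\int\mathbf e(x\xi)\,\frac{f(1/\xi)}{|\xi|}\,\frac{d^2\xi}{\pi},$$
a Fourier transform on $\mathbb C$. Let $U_j$ be multiplication by $\mathbf e(gx_j/x_{j+1})$, and let $S_a$ be the substitution $x_N\to x_N/a$. Integrating over one variable at a time gives
$$H[m]=\int m_N(a)\,\mathbf e\Big(a+\frac{gx_N}{ax_1}\Big)\,K_1U_1\cdots K_{N-1}U_{N-1}S_a\;d^\times a .$$
This proves (5.1). Taking $\epsilon=1$ gives the seminorm bound. The same argument shows that $H(h)$ is also bounded on $L^2((\mathbb C^\times)^N)$.

By (5.1), it remains to prove the other statements for $H[m_\epsilon\,\chi(\prod a_j)]$. Up to a phase, its kernel on $T\times T$ at the point $(x,x/a)$ is
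$$\int\mathbf e\Big(c\sum_ja_j+\frac bc\Big)\chi(c)^N\,m_\epsilon(ca)\,d^\times c,\qquad b=g\sum_j\frac{v_j}{a_j},\qquad v_j=\frac{x_j}{x_{j+1}},$$
and $a$ may be confined to a compact set. At each point, the second or the third derivative of the phase of $\mathbf e(b/c)\chi(c)^N$ with respect to $\arg c$ has modulus at least $|b|$. Van der Corput's lemma therefore bounds the kernel by a multiple of $(1+|b|)^{-1/3}$, uniformly in $\chi$.

Integrate the square of this bound over $a$, starting with the variable $1/a_j$ for which $|v_j|$ is largest. The result is $O((\max_j|v_j|)^{-2/3})$, which is integrable on $T$ because $\prod v_j=1$. So the operator is Hilbert–Schmidt. Continuity and decay in $\chi$ follow from dominated convergence and the Riemann–Lebesgue lemma. ∎

**Lemma 4.** *The operators $H(h)$ are normal and commute with each other.*

*Proof.* By Fuglede's theorem it is enough to show that, for test functions $f,f'$,
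$$\langle H(h')f',H(h)f\rangle=\langle H(h)^*f',H(h')^*f\rangle. \tag{5.2}$$

We first record a fact in one variable. For $\alpha\alpha'\ne0$ and a unitary character $\chi$ with exponent $\lambda$, the integral
$$\int\mathbf e(\alpha x+\alpha'/x)\,\chi(x)\,\rho(x/R)\,\rho\big(1/(R'x)\big)\,d^\times x \tag{5.3}$$
converges as $R,R'\to\infty$ independently. It is bounded by a multiple of $(1+|\lambda|)(1+|\log|\alpha||+|\log|\alpha'||)$. Indeed, for $|x|\ge\max(|\alpha|^{-1},2|\alpha'/\alpha|^{1/2})$, one integration by parts makes the integrand $O((1+|\lambda|)/|\alpha x|)$. The neighborhood of zero is symmetric, and the remaining annulus has logarithmic measure.

Choose $\tilde f\in C_c^\infty((\mathbb C^\times)^N)$ whose average over $\mathbb C^\times$ is $f$. In (5.2) we may replace $f$ by $\tilde f$ and integrate over $x\in(\mathbb C^\times)^N$. These integrals converge absolutely, because $H(h)\tilde f$ and $H(h')^*\tilde f$ are square-integrable and vanish unless $\prod x_j$ lies in a compact set. We can therefore insert the cutoffs of (5.3) in every $x_j$ and remove them in the limit.

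Write $X,Y,Y'$ for the products of the coordinates of $x,y,y'$, and put $d_j=y_j-y_j'$ and $\alpha_j=d_j/(y_jy_j')$. The two sides of (5.2) become integrals of $\overline{\tilde f(y)}f'(y')$, over a compact set, against the cut-off versions of
$$\int\mathbf e\Big(\sum_j\Big(\alpha_jx_j-\frac{g\,d_{j-1}}{x_j}\Big)\Big)\,h'(X/Y')\,\overline{h(X/Y)}\,d^\times x$$
and
$$\int\mathbf e\Big(\sum_j\Big(\frac{d_{j-1}}{x_{j-1}}-g\,\alpha_jx_{j-1}\Big)\Big)\,h'(Y/X)\,\overline{h(Y'/X)}\,d^\times x .$$
After Mellin inversion in $X$, both factorize into integrals (5.3). So both converge almost everywhere, with a locally integrable bound, and the limits do not depend on how the cutoffs are removed.

The substitution $x_{j-1}\to d_{j-1}/(\alpha_jx_j)$ sends $X$ to $YY'/X$ and turns the second integral into the first. Its only other effect is to change the radii of the cutoffs. This proves (5.2). ∎

### 5.2 The Hecke Eigenvalues

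Choose $h_0\in C_c^\infty(\mathbb C^\times)$ supported near $1$, with integral $1$. Using the principal branch of $w$, set
$$h_R(z)=N|w|^{N-1}\,\mathbf e(-Nw)\,h_0(z/R^N).$$
By (4.3) and the Riemann–Lebesgue lemma,
$$\lim_{R\to\infty}\int h_R\,\beta_u\,d^\times z=1\qquad(u\in\mathcal R). \tag{5.4}$$

**Lemma 5.** *For $f\in C_c^\infty(T)$ we have $H(h_R)f\to f$ in $L^2(T)$.*

*Proof.* The seminorms of $h_R$ grow polynomially in $R$. By (5.1) we may therefore insert the factor $\prod_j(1-\rho(a_j/\epsilon))$ into (2.2), with $\epsilon$ a fixed negative power of $R$. Call the result $I(x,z)$. For $|z|\asymp R^N$, its support in $x$ has volume $O(\log^{N-1}R)$.

Suppose first that $x$ lies in a fixed compact set. Then all $|a_j|\asymp R$, the inserted factor is $1$, and $b_j=O(1/R)$. The critical points of $\sum a_j$ on $\prod a_j=z$ are $a_1=\dots=a_N=w_k$, with Hessian determinant $Nw_k^{N-1}$ in logarithmic coordinates. Stationary phase gives
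$$I(x,z)=\frac1N|w|^{1-N}\sum_k\mathbf e(Nw_k)\,f(x)+O(R^{-N}).$$
As in (5.4), the integral of this against $h_R$ tends to $f(x)$, uniformly. It remains to show that $I=O(R^{-\infty})$, uniformly outside a suitable compact set.

Fix $x$ and $z$, and let $l_j=\log|a_j|$ at some point of the domain of integration. On the whole domain, $|a_j|\asymp e^{l_j}$ and $|b_j|\asymp e^{-l_{j+1}}$, with constants depending only on $f$ and $g$. Fix $c$ large compared with these constants, and call $j$ *good* if $l_j+l_{j+1}>c$.

For large $l=\log|z|=\sum l_j$, there is a good $j$ with $l_j\ge l/2N$. Otherwise every index with $l_j\ge l/2N$ could be paired with its successor, which has $l_{j+1}<0$, and we would get $l\le Nc+l/2$. Choose a good $j$ with $l_j$ maximal. There are two cases.

*Case 1: some $k$ has $\max(l_k,-l_{k+1})\le l_j-c$.* The vector field $a_j\partial_{a_j}-a_k\partial_{a_k}$ sends $W$ to $(a_j-b_j)-(a_k-b_k)$, which has modulus at least $|a_j|/2$. The higher derivatives of $W$ along it are $O(|a_j|)$. Repeated integration by parts gives $I=O(R^{-\infty})$.

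*Case 2: there is no such $k$.* Then $l_{k+1}>0$ implies $l_k>l_j-c$. Going backwards around the cycle from $j$, we find $l_k>l_j-c$ for all $k$. So all indices are good, and maximality gives $l_k\le l_j$. Hence all $a_k$ are comparable, and $x$ lies in a fixed compact subset of $T$. ∎

Next we derive the differential equations for $H_z$. Let $\chi$ have exponent $\lambda$, and put $K=\mathbf e(W)\chi(z)^{-1}$ with $z=\prod a_j$. This is a product of functions of the individual $x_j$. On it, $\mathsf L_j(\lambda)$ acts as a numerical matrix of determinant $-g$, which satisfies
$$\begin{pmatrix}a_j-b_{j-1}&g/x_j\\x_j&0\end{pmatrix}\begin{pmatrix}1\\y_{j-1}\end{pmatrix}=a_j\begin{pmatrix}1\\y_j\end{pmatrix}.$$
The product of these matrices has eigenvalues $z$ and $\kappa/z$, so $\mathsf t(\lambda)K=(z+\kappa/z)K$. The adjoint operators produce the complex conjugate matrices. The transposed operators, acting in $y$, give the same eigenvalues, because
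$$\Big(1,\ \frac g{x_{j+1}}\Big)\begin{pmatrix}a_j-b_j&g/y_j\\y_j&0\end{pmatrix}=a_j\Big(1,\ \frac g{x_j}\Big).$$
After Mellin inversion in $z$, we obtain on test functions
$$\sum_k\mathsf t_k\,\theta^kH_z=\sum_k(\theta^kH_z)\,\mathsf t_k=\Big(z+\frac\kappa z\Big)H_z,\qquad\sum_k\mathsf t_k^\dagger\,\theta^{\dagger k}H_z=\Big(\bar z+\frac{\bar\kappa}{\bar z}\Big)H_z. \tag{5.5}$$

**Proposition 1.** *$L^2(T)$ has an orthonormal basis of joint eigenvectors of the $H(h)$. Each joint eigenvector lies in $\mathcal H_u$ for some $u\in\mathcal R$, and its eigenvalue is $\int h\,\beta_u\,d^\times z$.*

*Proof.* The basis exists by Lemmas 3 and 4. Let $H(h)\psi=\beta(h)\psi$ with $\psi\ne0$. By Lemma 3, $\beta$ is a tempered distribution. By normality $\langle H(h)f,\psi\rangle=\beta(h)\langle f,\psi\rangle$, so Lemma 5 gives $\beta(h_R)\to1$. In particular $\beta\ne0$.

After averaging over $z$, the identities in (5.5) with the Hamiltonians on the left extend by continuity to all of $L^2(T)$, in the sense of distributions. Thus
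$$\sum_k\theta^k\beta\otimes\mathsf t_k\psi=(z+\kappa/z)\beta\otimes\psi.$$
Pairing with a test function $f$ such that $\langle\psi,f\rangle=1$ gives $L_u\beta=0$, where $u_k=\langle\mathsf t_k\psi,f\rangle$. Subtracting, we get $\sum_k\theta^k\beta\otimes(\mathsf t_k-u_k)\psi=0$.

The $\theta^k\beta$ are linearly independent. Otherwise $\beta$ would be a finite sum of generalized eigenvectors of $\theta$. If $\lambda$ is an eigenvalue of largest real part, then $(z+\kappa/z)\beta$ has a nonzero component with eigenvalue $\lambda+1$, while $t_u(\theta)\beta$ has none.

Hence $\mathsf t_k\psi=u_k\psi$. Pairing the middle expression in (5.5) with $\psi$ gives in the same way $\langle(\mathsf t_k-u_k)f,\psi\rangle=0$ for all test functions $f$. So $\psi\in\mathcal H_u$. The last identity in (5.5) now gives $L_u^\dagger\beta=0$. By Lemma 1, $u\in\mathcal R$ and $\beta$ is a multiple of $\beta_u$. By (5.4) the multiple is $1$. ∎

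### 5.3 Square-Integrable Solutions

Put $n=N-1$. We identify functions of $z_1,\dots,z_n$ with their Mellin transforms, so that $\theta_i=\lambda_i$ and $\theta_i^\dagger=\tilde\lambda_i$. The spaces $\mathcal P_n\subset\mathcal K_n$, the Vandermonde determinant $\Delta$ and the Lagrange polynomials $\ell_i$ are defined in Appendix A. Let $L_u^{(i)}$ denote $L_u$ acting in $z_i$. By the *minimal domain* of a differential operator we mean the domain of the closure of its restriction to test functions. The following result is proved in Appendix B.

**Proposition 2.** *There are a unitary map $\mathcal U:L^2(T)\to\mathcal K_n$, sending $C_c^\infty(T)$ into $\mathcal P_n$, and a nonzero real symmetric polynomial $\Pi$, with the following property. Suppose that $f\in C_c^\infty(T)$ or $\mathcal Uf\in\Pi(\lambda)\Pi(\tilde\lambda)\mathcal P_n$. Then $f$ lies in the minimal domain of every $\mathsf t_k$ and every $\mathsf t_k^\dagger$, and for all $u$*
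$$\mathcal U\big(t_u(s)-\mathsf t(s)\big)f=\sum_i\ell_i(s;\lambda)\,L_u^{(i)}\,\mathcal Uf,\qquad \mathcal U\big(t_{\bar u}(s)-\mathsf t^\dagger(s)\big)f=\sum_i\ell_i(s;\tilde\lambda)\,L_u^{(i)\dagger}\,\mathcal Uf .$$

**Proposition 3.** *If $u\notin\mathcal R$, then $\mathcal H_u=0$. If $u\in\mathcal R$, then $\mathcal U\mathcal H_u$ is spanned by $F_u=\prod_i\hat\beta_u(\chi_i)$. The $F_u$ are mutually orthogonal.*

*Proof.* For $F\in\mathcal K_n$, put $\Omega=\Delta(\lambda)F$ and $\tilde\Omega=\Delta(\tilde\lambda)F$. Both lie in $L^2((\mathbb C^\times)^n)$. The polynomial $\Delta_i(s;\lambda)=\Delta(\lambda)\ell_i(s;\lambda)$ does not involve $\lambda_i$, so it commutes with $L_u^{(i)}$. For $G\in\mathcal P_n$ and real $s$ we therefore have
$$\begin{aligned}\Big(\sum_i\ell_i(s;\lambda)L_u^{(i)}G,\,F\Big)&=\Big\langle G,\,\sum_i\Delta_i(s;\tilde\lambda)L_u^{(i)\dagger}\Omega\Big\rangle,\\ \Big(\sum_i\ell_i(s;\tilde\lambda)L_u^{(i)\dagger}G,\,F\Big)&=\Big\langle G,\,\sum_i\Delta_i(s;\lambda)L_u^{(i)}\tilde\Omega\Big\rangle .\end{aligned} \tag{5.6}$$

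*Existence.* For $F=F_u$ we have $\Omega=\det(\theta^{j-1}\beta_u(z_i))$. This is square-integrable by (4.4), since $j-1\le N-2$. So $F_u$ is a nonzero element of $\mathcal K_n$. Holomorphic and antiholomorphic operators commute, so $L_u^{(i)\dagger}\Omega=L_u^{(i)}\tilde\Omega=0$. Taking $G=\mathcal Uf$ in (5.6), with $f$ a test function, shows that $\mathcal U^{-1}F_u\in\mathcal H_u$.

*Uniqueness.* Let $\psi\in\mathcal H_u$ and $F=\mathcal U\psi$. By Proposition 2, the left sides of (5.6) vanish for $G\in\Pi(\lambda)\Pi(\tilde\lambda)\mathcal P_n$. The distributions on the right are symmetric, so they are annihilated by $\Pi(\lambda)\Pi(\tilde\lambda)$. These are polynomial identities in $s$, and we may substitute for $s$ the operators $\tilde\lambda_1$ and $\lambda_1$ respectively, acting from the left. This gives
$$\Pi(\lambda)\Pi(\tilde\lambda)\Delta(\tilde\lambda)\,L_u^{(1)\dagger}\Omega=0,\qquad\Pi(\lambda)\Pi(\tilde\lambda)\Delta(\lambda)\,L_u^{(1)}\tilde\Omega=0 .$$
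These equations have constant coefficients in $z_2,\dots,z_n$. They therefore hold in the variable $z_1$ for almost every choice of unitary characters $\chi_2,\dots,\chi_n$. Lemma 2 applies with $p=\Delta(\,\cdot\,,\lambda_2,\dots,\lambda_n)$. It shows that $F=0$ if $u\notin\mathcal R$, and otherwise that $F=c(\chi_2,\dots,\chi_n)\hat\beta_u(\chi_1)$. Since $F$ is symmetric, it is a multiple of $F_u$.

*Orthogonality.* Let $u\ne v$ lie in $\mathcal R$. By the Cauchy–Binet formula,
$$(F_u,F_v)=n!\,\det\big(\langle\theta^j\beta_u,\theta^k\beta_v\rangle\big)_{j,k=0}^{N-2}.$$
Combine the rows with the coefficients of the nonzero polynomial $t_u-t_v$. The $k$-th entry of this combination is $-\langle L_v\beta_u,\theta^k\beta_v\rangle$. Insert the cutoff $\rho(z/R)\rho(1/(Rz))$ and integrate by parts, using $L_v^\dagger\theta^k\beta_v=0$. What remains are integrals of $\beta_u\,\overline{\theta^{\dagger l}\theta^k\beta_v}$ with $l\le N-1$, against bounded functions on annuli of bounded measure. By (4.4) they are $O(R^{-1/N})$. So the rows are dependent and $(F_u,F_v)=0$. ∎

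Propositions 1 and 3 together prove Part I of Theorem 1. They also show that every $\mathcal H_u$ with $u\in\mathcal R$ contains a vector of the Hecke eigenbasis, since otherwise it would be orthogonal to the whole basis.

### 5.4 The Hecke Operators at a Point

For unitary $\chi$, the number $\widehat{h\beta_u}(\chi)$ is the eigenvalue of $H(h\chi^{-1})$ on $\mathcal H_u$. By Lemma 3, these operators form a precompact set of compact operators. Hence $\delta_u(h)=\sup_\chi|\widehat{h\beta_u}(\chi)|$ is bounded in $u$, and tends to zero as $u$ leaves the finite subsets of $\mathcal R$.

The equation $L_u\beta_u=0$ and the Leibniz rule give
$$\sum_{k\ge0}\frac{(-1)^k}{k!}\,t_u^{(k)}(\lambda)\;\widehat{(\theta^kh)\beta_u}=\big((z+\kappa/z)\,h\beta_u\big)^{\wedge}.$$
Let $d_u(\lambda)$ be the distance from $\lambda$ to the roots of $t_u$. Where $d_u\ge1$, both $1/t_u$ and $t_u^{(k)}/t_u$ with $k\ge1$ are $O(1/d_u)$. Induction on $m$, for all $h$ at once, therefore gives
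$$|\widehat{h\beta_u}(\chi)|\le\min\big(\delta_u(h),\ c_{h,m}(1+d_u(\lambda))^{-m}\big), \tag{5.7}$$
with constants independent of $u$.

Integrating over $\chi$ gives $\sup|h\beta_u|\lesssim\delta_u(h)^{1/2}$. So $\beta_u\to0$ locally uniformly as $u$ leaves finite sets. The operator acting on each $\mathcal H_u$ by $\beta_u(z)$ is thus compact, normal and norm-continuous in $z$. It agrees with $H_z$ on test functions, because the matrix elements of both are continuous in $z$ and have the same averages.

By the determinant in (4.4), the functions $\theta^k\beta_u$ with $k<N$ are linearly independent. So $\beta_u$ is nonzero and determines $u$. Hence there is no common kernel and the joint spectrum is simple. This proves Part II of Theorem 1. ∎

## 6 Proof of Corollary

**Part I.** The first statement follows from Theorem 1 and Lemma 1. Suppose that the $\Sigma_j$ are distinct. The characteristic polynomial is real exactly when conjugation permutes them. In that case $E$ is real up to a factor exactly when $\bar q=cq$ for some constant $c$. Since $\deg q<N$, this can be tested at the $N$ points $\Sigma_{j'}=\overline{\Sigma_j}$. By (4.2) it becomes $\overline{\zeta_j}=c\,\zeta_{j'}$.

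**Part II.** The set $\mathcal R$ is infinite because $L^2(T)$ is infinite-dimensional. Suppose that infinitely many of its points lie in a bounded set. For these points $d_u(\lambda)\ge|\lambda|-\text{const}$, so (5.7) shows that all derivatives of $\beta_u$ tend to zero locally uniformly. This contradicts the value of the determinant in (4.4).

If a polynomial $p(u,\bar u)$ vanishes on $\mathcal R$, then $p(\mathsf t,\mathsf t^\dagger)f$ is orthogonal to every $\mathcal H_u$ for each test function $f$. So $p(\mathsf t,\mathsf t^\dagger)=0$. The principal symbols of the $\mathsf t_k$ and $\mathsf t_k^\dagger$ are the elementary symmetric polynomials of degrees $2,\dots,N$ in the momenta, and their conjugates. They are algebraically independent, so $p=0$.

**Part III.** Multiplication by $\Delta(\lambda)$ maps $\mathcal K_n$ unitarily onto the antisymmetric square-integrable functions. It sends the orthogonal basis $F_u$ to the stated determinants. ∎

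## 7 Outlook

Together with [12], Theorem 1 describes both Toda spectra through one connection matrix. The real chain requires $E$ to be proportional to the identity, for suitably aligned bases. The complex chain requires $M$ to be real and $E$ to be real up to a factor.

Several questions remain. We have not determined which permutations occur in (2.3), and we have not studied the Hecke operators of the higher exterior powers. The statement of Part I also has a natural analogue for the affine Toda system of any simple group. Our proof uses the $2\times2$ Lax matrix, so that case requires a different argument.

## Appendix A. Conventions for the Mellin Transform

Inner products are linear in the first argument and use the measure $d^\times z$, so that $\theta^\dagger=-\bar z\partial_{\bar z}$. For a polynomial in $s$, the adjoint is taken coefficient by coefficient. A function on $(\mathbb C^\times)^n$ is *Schwartz* if all its derivatives in $\theta_i,\theta_i^\dagger$ decay faster than any power of the $|z_i|^{\pm1}$. A *tempered* distribution is a continuous functional on this space.

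Characters of $\mathbb C^\times$ are written
$$\chi(z)=z^\lambda\bar z^{-\tilde\lambda},\qquad\lambda+\tilde\lambda\in\mathbb Z,\qquad\operatorname{Re}\chi=\operatorname{Re}(\lambda-\tilde\lambda).$$
The unitary ones have $\tilde\lambda=\bar\lambda$ and $\lambda\in\frac12\mathbb Z+i\mathbb R$. They carry the dual Haar measure $d\chi$.

The Mellin transform $\hat f(\chi)=\int f\chi^{-1}d^\times z$ identifies Schwartz functions with entire functions that decrease rapidly on every strip $|\operatorname{Re}\chi_i|\le c$. It turns $\theta_i$ and $\theta_i^\dagger$ into $\lambda_i$ and $\tilde\lambda_i$. It turns multiplication by $z_i$ into the shift $Z_i:\lambda_i\to\lambda_i-1$, and multiplication by $\bar z_i$ into $\bar Z_i:\tilde\lambda_i\to\tilde\lambda_i+1$.

Let $\mathcal P_n$ be the space of Mellin transforms of symmetric Schwartz functions, and put
$$\Delta(\lambda)=\prod_{i<j}(\lambda_j-\lambda_i),\qquad\ell_i(s;\lambda)=\prod_{j\ne i}\frac{s-\lambda_j}{\lambda_i-\lambda_j}.$$
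We denote by $\mathcal K_n$ the Hilbert space of symmetric functions of $n$ unitary characters, with inner product $(F,G)=\int F\bar G\,|\Delta(\lambda)|^2d\chi$.

The gamma function of the complex field is
$$\gamma(\chi)=\frac{\Gamma(\lambda)}{\Gamma(1+\tilde\lambda)}=\pm\frac{\Gamma(-\tilde\lambda)}{\Gamma(1-\lambda)},\qquad\gamma(z\chi)=\lambda\,\gamma(\chi),\qquad\gamma(\bar z\chi)=\tilde\lambda\,\gamma(\chi). \tag{A.1}$$
Use the first expression when $\lambda+\tilde\lambda\ge0$ and the second otherwise. They show that $\gamma$ is holomorphic for $\operatorname{Re}\chi>0$. On closed strips in that region, Stirling's formula gives
$$|\gamma(\chi)|\lesssim(1+|\lambda|)^{\operatorname{Re}\chi-1}. \tag{A.2}$$

## Appendix B. The Open Chain and Its Plancherel Theorem

Here we prove Proposition 2. In this appendix $\theta_j=x_j\partial_{x_j}$. Write $\mathsf L_k(s)\cdots\mathsf L_1(s)=\left(\begin{smallmatrix}A_k&B_k\\C_k&D_k\end{smallmatrix}\right)$, so that
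$$\begin{aligned}A_k&=(s+\theta_k)A_{k-1}+g\,x_k^{-1}C_{k-1},&C_k&=x_kA_{k-1},\\B_k&=(s+\theta_k)B_{k-1}+g\,x_k^{-1}D_{k-1},&D_k&=x_kB_{k-1}.\end{aligned} \tag{B.1}$$
The leading coefficient of $C_k$ is $x_k$, and the subleading coefficient of $A_k$ is $\theta_1+\dots+\theta_k$. So once $x_k$ is inverted, (B.1) can be solved successively for $A_{k-1}$, $\theta_k$ and $C_{k-1}$ in terms of $A_k$ and $C_k$. Similarly one recovers $B_{k-1}$ and $D_{k-1}$ using $B_k$ and $D_k$.

### B.1 Minimal Domains

We work on $L^2((\mathbb C^\times)^n)$ and put $\mathsf P=\theta_1+\dots+\theta_n$. For $0\le k\le n$ we define three objects.

- $\mathcal G_k$ consists of the coefficients of $A_k,B_k,C_k,D_k$, the operators $x_j^{\pm1},\theta_j$ with $j>k$, and all their adjoints.
- $\mathcal E_k^r$ consists of the $f\in L^2$ with compact support in $x_{k+1},\dots,x_n$ that are sent into $L^2$, as distributions, by every word of length at most $r$ in $\mathcal G_k$.
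- $\mathcal O_k$ is spanned by the products $S\,\mathsf m$, where $\mathsf m$ is a coefficient of $A_k,B_k,C_k$ or $D_k$, and $S$ is a polynomial in $\mathsf P$ and the $x_j^{\pm1},\theta_j$ with $j>k$.

By (B.1), $\mathcal O_k\subset\mathcal O_{k-1}$.

**Lemma 6.** *For $O\in\mathcal O_k$ and $r$ large enough, $\mathcal E_k^r$ lies in the minimal domains of $O$ and of $O^\dagger$.*

*Proof.* For $k=0$ this follows by mollification. We proceed by induction on $k$, taking $r$ large enough for each of the finitely many steps below.

Let $\mathsf a$ be a coefficient of $A_k$ or $B_k$, and let $\mathsf c$ be the corresponding coefficient of $C_k$ or $D_k$. Write $\partial=\partial_{x_k}$. For a function $h(x_k)$,
$$[\mathsf a,h]=(\partial h)\,\mathsf c,\qquad[\mathsf a^\dagger,h]=-(\bar\partial h)\,\mathsf c^\dagger,\qquad[\mathsf c,h]=[\mathsf c^\dagger,h]=0. \tag{B.2}$$
Each element of $\mathcal G_{k-1}$ is a polynomial in $\mathcal G_k$, $x_k^{-1}$ and $\bar x_k^{-1}$, and (B.2) lets us move functions of $x_k$ to the left of any word. So multiplication by $h\in C_c^\infty(\mathbb C^\times)$ maps $\mathcal E_k^r$ into $\mathcal E_{k-1}^{r'}$, where $r'\to\infty$ with $r$. By induction, we may integrate by parts whenever such a factor $h$ is present.

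From (B.2), $[\mathsf a^\dagger,[\mathsf a,h]]=-(\partial\bar\partial h)\,\mathsf c^\dagger\mathsf c$. Apply this to $f\in\mathcal E_k^r$, pair with $f$, expand the commutators and integrate by parts. We obtain
$$\big|\langle(\partial\bar\partial h)\,\mathsf cf,\mathsf cf\rangle\big|\le c_f\sup|h|,\qquad h\in C_c^\infty(\mathbb C^\times). \tag{B.3}$$

For $R\ge1$, let $\tau_R$ equal $(R|x_k|)^{-1}$ where $R\le|\log|x_k||\le2R$, and zero elsewhere. Choose a smooth convex function $\Theta$ that vanishes on $(-\infty,-3]$ and has $\Theta''\ge1$ on $[-2,-1]$. Take $h=\Theta(\log|x_k|/R)\,\rho(x_k)$, which is bounded uniformly in $R$. For $|x_k|\le1$ we have $\partial\bar\partial h\ge\tau_R^2/4$. For $|x_k|\ge1$, both $\partial\bar\partial h$ and $\tau_R$ are uniformly bounded. Hence (B.3) gives
$$\sup_R\|\tau_R\,\mathsf cf\|<\infty. \tag{B.4}$$

Now put $\rho_R=\rho(\log|x_k|/R)$. Then $\rho_Rf\to f$, and $\rho_Rf$ lies in the minimal domain of $O$ by induction. All $\theta_k^j\rho_R$ are uniformly bounded, and all $\theta_k^j\partial\rho_R$ are $O(\tau_R)$. Moreover $[\mathsf P,\mathsf c]$ is a multiple of $\mathsf c$. So by (B.2), $\|O\rho_Rf\|$ is bounded by a constant plus finitely many terms of the form (B.4), with $f$ replaced by some $Sf$. Thus $O\rho_Rf$ is bounded in $L^2$. A closed graph is weakly closed, so $f$ lies in the minimal domain of $O$.

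Since $\mathsf c$ and $\mathsf c^\dagger$ commute, (B.3) also holds for $\mathsf c^\dagger$, and the argument for $O^\dagger$ is the same. ∎

### B.2 The Plancherel Theorem

Define
$$\Pi_r(\lambda)=\prod_{i\ne j}\ \prod_{m=-r}^{r}(\lambda_i-\lambda_j+m)^r,\qquad\mathcal P_n^{(r)}=\Pi_r(\lambda)\Pi_r(\tilde\lambda)\,\mathcal P_n .$$

**Theorem 2.** *For every $n\ge1$ there is a unitary map $\mathcal W_n:L^2((\mathbb C^\times)^n)\to\mathcal K_n$, which sends test functions continuously into $\mathcal P_n$ and transforms*
$$A_n\to\prod_i(s-\lambda_i),\qquad C_n\to\sum_i\ell_i(s;\lambda)Z_i^{-1},\qquad B_n\to-(-g)^n\sum_i\ell_i(s;\lambda)Z_i. \tag{B.5}$$
*The adjoints are transformed by the same formulas with $\tilde\lambda,\bar Z_i,\bar g$ in place of $\lambda,Z_i,g$. These relations hold on test functions and on $\mathcal W_n^*\mathcal P_n^{(1)}$. Moreover $\mathcal W_n^*\mathcal P_n^{(2r)}\subset\mathcal E_n^r$.*

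*Proof.* We use induction on $n$, starting from the identity map $\mathcal W_0$ of $\mathbb C$.

**1. Construction.** For a test function $f$, let $G(\xi,\omega)$ be the transform by $\mathcal W_{n-1}$ of $\int f(\,\cdot\,,x_n)\,\omega(x_n)\,d^\times x_n$. Here $\omega$ is a character, and $\xi=(\xi_1,\dots,\xi_{n-1})$ are characters with exponents $\nu_j,\tilde\nu_j$. Put
$$\mathcal W_nf(\chi)=\int G\Big(\xi,\frac{\prod\chi_i}{\prod\xi_j}\Big)K(\chi,\xi)\,\Delta(\nu)\Delta(\tilde\nu)\,d\xi,\qquad K=\prod_j\xi_j\big((-1)^ng\big)\prod_{i,j}\gamma(\chi_i/\xi_j).$$
The contour is $\operatorname{Re}\xi_j=c_j$, for any constants $c_j<\min_i\operatorname{Re}\chi_i$. By (A.2) the integral converges and does not depend on the $c_j$. So $\mathcal W_nf$ is entire and symmetric. It grows at most polynomially on each strip, with an exponent independent of $f$.

**2. The relations on test functions.** By (B.1), $C_n(\lambda_i)$ multiplies the integrand by $\prod_j(\lambda_i-\nu_j)$ and replaces $\omega$ by $z\omega$. By (A.1) this is the shift $Z_i^{-1}$. Since $C_n$ has degree $n-1$, its formula follows by interpolation.

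The first term of $A_n$ in (B.1) multiplies the integrand by $(s-\sum\lambda_i+\sum\nu_j)\prod_j(s-\nu_j)$. The second is a sum over $j$ of terms in which $\xi_j$ is shifted. In the $j$-th term, $\Delta(\nu)\ell_j(s;\nu)$ is a polynomial independent of $\nu_j$. We may therefore take $z\xi_j$ as the new variable and move the contour back. By (A.1), the total multiplier is
$$\Big(s-\sum_i\lambda_i+\sum_j\nu_j\Big)\prod_j(s-\nu_j)+\sum_j\ell_j(s;\nu)\prod_i(\nu_j-\lambda_i)=\prod_i(s-\lambda_i).$$

For $\varepsilon=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ one checks that $\mathsf L_j(s)^{\mathsf T}\varepsilon\,\mathsf L_j(s+1)=-g\,\varepsilon$. Hence
$$A_n(s)D_n(s+1)-C_n(s)B_n(s+1)=(-g)^n.$$
Applying $\mathcal W_n$ and setting $s=\lambda_i$ gives the formula for $B_n$.

The computation for the adjoints is identical, with $\bar z$ in place of $z$ and $s-1$ in place of $s+1$. The formula for $A_n$ shows that multiplying $\mathcal W_nf$ by a symmetric polynomial in $\lambda$ gives the transform of another test function. The uniform growth exponent then forces rapid decay, so $\mathcal W_n$ maps test functions continuously into $\mathcal P_n$.

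**3. Isometry.** Each difference operator in (B.5) is adjoint to its antiholomorphic partner on $\mathcal P_n$, for the inner product of $\mathcal K_n$. Indeed, $\Delta(\lambda)\Delta(\tilde\lambda)\ell_i(s;\lambda)$ is a polynomial that commutes with $Z_i$, and $Z_i$ is adjoint to $\bar Z_i$ for the measure $d\chi$.

Consider the differential operators $D$ such that $(\mathcal W_nDf,\mathcal W_nf')=(\mathcal W_nf,\mathcal W_nD^\dagger f')$ for all test functions $f,f'$. They form an algebra that is closed under $\dagger$ and contains $x_j^{-1}$ whenever it contains $x_j$. It contains the coefficients of $A_n$ and $C_n$. By the remark after (B.1), it contains all $x_j$ and $\theta_j$. The Schwartz kernel of the form $(\mathcal W_nf,\mathcal W_nf')$ is thus annihilated by $x_j-x_j'$ and $\bar x_j-\bar x_j'$, and is translation invariant. So this form is a constant multiple of $\langle f,f'\rangle$.

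To see that the constant is nonzero, fix $\chi$ with $0<\operatorname{Re}\chi_i<1/n$ and take $c_j=0$. By (A.2), $K(\chi,\cdot)$ is a nonzero element of $\mathcal K_{n-1}$. Take $f=f_1\otimes f_2$ and let $f_2$ tend to the delta function at $1$. Then $\mathcal W_nf(\chi)$ tends to $(\mathcal W_{n-1}f_1,\bar K)$, which by induction is nonzero for some $f_1$. We may therefore normalize $\mathcal W_n$ to be an isometry. By analyticity, this also shows that on each connected component of the unitary characters, some $\mathcal W_nf$ is nonzero almost everywhere.

**4. Regularity of $\mathcal W_n^*G$.** The polynomial $Z_i^{\pm1}\Pi_r$ is divisible by $\Delta\,\Pi_{r-1}$. So the operators in (B.5) and their partners map $\mathcal P_n^{(r)}$ into $\mathcal P_n^{(r-1)}$. Pairing with test functions and using the adjointness from step 3, we see that $\mathcal W_n^*$ intertwines them with the corresponding differential operators on $\mathcal P_n^{(1)}$, in the sense of distributions. Since $D_n=[B_n,x_n]$, it follows that $\mathcal W_n^*\mathcal P_n^{(2r)}\subset\mathcal E_n^r$.

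**5. Surjectivity.** Let $\mathsf Q=\mathcal W_n\mathcal W_n^*$ be the projection onto the range. Let $\mathsf a$ be a coefficient of $A_n$, and let $p(\lambda)$ be the corresponding coefficient of $\prod(s-\lambda_i)$. For $G\in\mathcal P_n^{(r)}$ with $r$ large, Lemma 6 puts $\mathcal W_n^*G$ in the minimal domain of $\mathsf a$. Hence
$$p\,\mathsf QG=\mathcal W_n\,\mathsf a\,\mathcal W_n^*G=\mathsf Q\,pG.$$
The space $\mathcal P_n^{(r)}$ is a core for multiplication by $p$, because a symmetric tempered function orthogonal to $\mathcal P_n$ vanishes almost everywhere. By Fuglede's theorem, $\mathsf Q$ commutes with the spectral projections of $p$.

The elementary symmetric polynomials in $\lambda$ separate unordered tuples of unitary characters. So $\mathsf Q$ is multiplication by the indicator function of a set. By the last sentence of step 3 this set has full measure, and $\mathsf Q=1$. ∎

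### B.3 Proof of Proposition 2

Take $n=N-1$ and identify $T$ with $(\mathbb C^\times)^n$ by setting $x_N=1$. Then $\theta_N=-\mathsf P$, and
$$\mathsf t(s)=(s-\mathsf P)A_n(s)+B_n(s)+g\,C_n(s).$$
The coefficients of $\mathsf t(s)$ lie in $\mathcal O_n$. Put $\mathcal U=\prod_i\chi_i(g/\kappa)\cdot\mathcal W_n$. The prefactor is unitary and preserves every $\mathcal P_n^{(r)}$. Lemma 6 and Theorem 2 give the statement on minimal domains, with $\Pi=\Pi_r$ for large $r$.

By (B.5), $\mathcal U$ transforms $\mathsf t(s)$ into
$$\Big(s+\sum_i\lambda_i\Big)\prod_i(s-\lambda_i)+\sum_i\ell_i(s;\lambda)\big(Z_i+\kappa Z_i^{-1}\big).$$
The difference between $t_u(s)$ and the first term has degree at most $n-1$ and equals $t_u(\lambda_i)$ at $s=\lambda_i$. Lagrange interpolation gives the first formula of Proposition 2. The second follows in the same way from the adjoint relations. ∎
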